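# The price of maximal error in multiple access: converses from coupled genie receivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dueck showed in 1978 that a multiple-access channel (MAC) can lose capacity when every message pair, rather than the average pair, must be decoded reliably. We prove that the Gaussian MAC loses capacity at all positive powers: exactly one point of its sum-capacity face remains achievable. For almost every discrete MAC with a sufficiently large output alphabet, we prove that the two capacity regions coincide if and only if time sharing between the users is optimal. We also lower the best upper bound on the zero-error sum capacity of the binary adder channel from 1.48007 to 1.4602 bits. The proofs adapt Somekh-Baruch's genie-receiver method from mismatched decoding.

## 1. Background and results

A length-$n$ code has message sets $\mathcal U,\mathcal V$, deterministic encoders $x(\cdot),y(\cdot)$, and a decoder. The region $\mathcal R_{\max}$ consists of the pairs $(R_1,R_2)$ for which there are codes with
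$$\ln|\mathcal U|=nR_1+o(n),\qquad \ln|\mathcal V|=nR_2+o(n),$$
whose error probability, maximized over message pairs, tends to zero. The region $\mathcal R_{\rm avg}$ is defined in the same way using average error. Rates are in nats unless stated otherwise.

Ahlswede and Liao determined $\mathcal R_{\rm avg}$ for discrete channels, and Cover and Wyner did so for the Gaussian channel (see [1]). Much less is known about $\mathcal R_{\max}$, and its determination is open [2, 3]. Strict inclusion is known for special channels, including Dueck's contraction channel [4, 5] and the binary adder channel [6]. Randomized encoders remove the difference [7].

### The Gaussian MAC

Here $Z^n=x(u)+y(v)+N$, where $N\sim\mathcal N(0,I_n)$, $|x(u)|^2\le nP_1$ and $|y(v)|^2\le nP_2$. Put $C(s)=\frac12\ln(1+s)$ and $P=P_1+P_2$. The average-error region is the pentagon
$$R_1\le C(P_1),\qquad R_2\le C(P_2),\qquad R_1+R_2\le C(P).$$
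To my knowledge, this pentagon was also the best outer bound on $\mathcal R_{\max}$, and it was not known whether the two regions coincide.

Single-user codes in disjoint time slots show that $\mathcal R_{\max}$ contains the compact time-division region
$$\mathcal T=\bigcup_{0\le\theta\le1}\big[0,\theta C(P_1/\theta)\big]\times\big[0,(1-\theta)C(P_2/(1-\theta))\big].$$

**Theorem 1.** Let $P_1,P_2>0$. If $(R_1,R_2)\in\mathcal R_{\max}$ has $\ell_1$-distance $\Delta$ from $\mathcal T$, then
$$R_1+R_2\le C(P)-\frac{3\Delta^4}{(1+P)^2}.$$
The only point of $\mathcal R_{\max}$ with sum rate $C(P)$ is $R_i=(P_i/P)\,C(P)$. In particular, $\mathcal R_{\max}\ne\mathcal R_{\rm avg}$. The uniqueness statement holds for any number of users, with $P=\sum_iP_i$.

### Generic discrete channels

Let $W(z|x,y)$ be a discrete memoryless MAC. Let $C_1$ be the largest capacity of user 1 when user 2 sends a fixed symbol, and define $C_2$ symmetrically. The *time-sharing triangle*, with vertices $(0,0),(C_1,0),(0,C_2)$, is always contained in $\mathcal R_{\max}$.

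**Theorem 2.** Fix alphabets with $|\mathcal X|,|\mathcal Y|\ge2$ and $|\mathcal Z|\ge\max\{|\mathcal X||\mathcal Y|,5\}$. For Lebesgue-almost every channel $W$:

1. $\mathcal R_{\max}=\mathcal R_{\rm avg}$ if and only if $\mathcal R_{\rm avg}$ is the time-sharing triangle.
2. The two sum capacities coincide if and only if the average-error sum capacity equals $\max\{C_1,C_2\}$.

Thus, on these alphabets, Dueck's gap occurs for almost every channel on which simultaneous transmission helps. Proposition 7 gives a criterion for an individual channel.

### The binary adder channel

For $Z=X+Y$ with binary inputs, maximal error below one means zero error. A code is then a pair $\mathcal A,\mathcal B\subseteq\{0,1\}^n$ whose $|\mathcal A||\mathcal B|$ integer sums are distinct.

Lindström's 1969 upper bound of $3/2$ bits on the sum rate [8] stood until 2026. Zhang [9] lowered it to about $1.4884$, and Yu [10] then obtained $1.480063\ldots$. The best lower bound is $1.318639\ldots$ [10].

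**Theorem 3.** For every $n$, every such pair satisfies $|\mathcal A||\mathcal B|<2^{1.4602\,n}$.

This essentially doubles the known gap below $3/2$. We do not determine the exact zero-error sum capacity, nor the whole of $\mathcal R_{\max}$ for the Gaussian MAC.

### The method

Somekh-Baruch [11] attaches an auxiliary receiver to a single-user channel. Its output narrows the codebook to a list, which a genie gives to the real decoder. Two codewords in the same list have constrained joint statistics, and those constraints yield a converse.

We attach an auxiliary receiver to *each user*, correlate the two auxiliary outputs, and draw one message from each posterior list. A maximal-error decoder must still work on these correlated messages. Correlation $\rho$ costs only $O(\rho^2n)$ in message entropy, but it can reduce the information carried by the channel by order $\rho n$.

Correlated message pairs already underlie the converses in [4, 6, 12]. The new step is to construct them for arbitrary codebooks, including codebooks that are exponentially sparse in the input space. For the adder channel, the other user's codeword serves as the auxiliary output.

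We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_1$ for the sum of singular values.

## 2. Coupling two lists

**Lemma 4.** Consider codes achieving $(R_1,R_2)$ under maximal error. Uniformly over all joint laws of the messages $(U,V)$ with uniform marginals,
$$n(R_1+R_2)\le I(U;V)+I(U,V;Z^n)+o(n),\tag{1}$$
$$nR_1\le I(U;V)+I(U;Z^n|V)+o(n).\tag{2}$$
The analogue of (2) holds for user 2.

*Proof.* Under any message law, the error probability is at most the maximal error probability. Fano's inequality gives $H(U,V|Z^n)=o(n)$. Now use $H(U,V)=H(U)+H(V)-I(U;V)$ and $H(U|V)=H(U)-I(U;V)$. ∎

**Lemma 5.** Let $U,V$ be finite random variables, and let $a=a(U)$ and $b=b(V)$ be centered vectors of the same dimension. Suppose we are given joint laws of $(U,G)$ and of $(V,G')$, where $G,G'$ are standard Gaussian vectors in $\mathbb R^d$. Put
$$A=\mathbb E[aG^{\mathsf T}],\qquad B=\mathbb E[bG'^{\mathsf T}].$$
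For every $\rho\in[0,1)$ there is a coupling of $U$ and $V$ with
$$I(U;V)\le-\frac d2\ln(1-\rho^2),\qquad
\mathbb E\langle a,b\rangle\le-\rho\|A^{\mathsf T}B\|_1+\rho^2\sqrt{\mathbb E|a|^2\,\mathbb E|b|^2}.$$

*Proof.* Replacing $G'$ by $OG'$, with $O$ orthogonal, replaces $B$ by $BO^{\mathsf T}$. By polar decomposition we may therefore assume $\operatorname{tr}(A^{\mathsf T}B)=\|A^{\mathsf T}B\|_1$.

Make $(G,G')$ jointly Gaussian with cross-covariance $-\rho I_d$. Given these vectors, independently draw $U$ from $P_{U|G}$ and $V$ from $P_{V|G'}$. The marginals are preserved, and data processing gives the information bound.

Let $f(G)=\mathbb E[a|G]$ and $g(G')=\mathbb E[b|G']$. Write $f_k,g_k$ for their Hermite components of degree $k$. Then $f_0=g_0=0$, $f_1(G)=AG$ and $g_1(G)=BG$. By Mehler's formula,
$$\mathbb E\langle a,b\rangle=\sum_{k\ge1}(-\rho)^k\,\mathbb E\langle f_k(G),g_k(G)\rangle.$$
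The first term is $-\rho\operatorname{tr}(A^{\mathsf T}B)$. By Cauchy–Schwarz, the others sum to at most $\rho^2\sqrt{\mathbb E|f|^2\,\mathbb E|g|^2}$. Conditional expectation contracts $L^2$, which finishes the proof. ∎

## 3. The Gaussian MAC

We need an auxiliary output that is exactly Gaussian and whose correlation with the codeword accounts for the whole rate. The innovation of a continuously observing receiver has both properties. The same process underlies Eldan's stochastic localization [13].

**Lemma 6.** Let $X=x(U)\in\mathbb R^n$, where $U$ is finite, and let $K=\operatorname{Cov}X$. There is a standard Gaussian vector $G\in\mathbb R^n$, jointly distributed with $U$, such that $M=\mathbb E[(X-\mathbb EX)G^{\mathsf T}]$ is symmetric and positive semidefinite, and
$$\operatorname{tr}M=2I(X;X+N),\qquad e^{\mathsf T}Me\le\ln(1+e^{\mathsf T}Ke)\quad\text{whenever }|e|=1.$$

*Proof.* Let $\beta$ be a standard Brownian motion in $\mathbb R^n$, independent of $U$. Put
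$$S_\tau=\tau X+\beta_\tau,\qquad \hat X_\tau=\mathbb E[X\mid S_\sigma,\ \sigma\le\tau].$$
We use two classical facts about bounded signals in white noise.

- The innovations theorem [14] says that $S_\tau-\int_0^\tau\hat X_\sigma\,d\sigma$ is a standard Brownian motion.
- Duncan's identity [15], together with the sufficiency of $S_1$ for $X$, gives $I(X;S_1)=\frac12\int_0^1\mathbb E|X-\hat X_\tau|^2\,d\tau$.

Thus $G=\beta_1+\int_0^1(X-\hat X_\tau)\,d\tau$ is standard Gaussian. By independence of $\beta$ and orthogonality of the estimation error,
$$M=\int_0^1\mathbb E\big[(X-\hat X_\tau)(X-\hat X_\tau)^{\mathsf T}\big]\,d\tau.$$
This proves symmetry, positivity and the trace identity.

Put $k=e^{\mathsf T}Ke$. The best affine estimate of $e^{\mathsf T}X$ from $e^{\mathsf T}S_\tau$ has mean square error $k/(1+\tau k)$. The conditional mean does at least as well. Integrating over $\tau$ gives the last claim. ∎

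**Proof of Theorem 1.** Take codes achieving $(R_1,R_2)$. Let $X=x(U)$ and $Y=y(V)$ for uniform messages. The only consequence of the power constraints that we use is
$$\operatorname{tr}\operatorname{Cov}X\le nP_1,\qquad\operatorname{tr}\operatorname{Cov}Y\le nP_2.\tag{3}$$
Let $M_1,M_2$ be the matrices given by Lemma 6. Inequality (2), applied with independent messages, gives
$$2nR_j\le\operatorname{tr}M_j+o(n),\qquad j=1,2.\tag{4}$$

*Step 1: outside $\mathcal T$, the two matrices overlap.* Let $e_1,\dots,e_n$ be an orthonormal eigenbasis of $M_1$. Put $a_i=e_i^{\mathsf T}M_1e_i$ and $b_i=e_i^{\mathsf T}M_2e_i$. These numbers are nonnegative, and $\operatorname{tr}(M_1M_2)=\sum_i a_ib_i$.

Let $J=\{i:a_i\ge b_i\}$ and $\theta=|J|/n$. Lemma 6, (3) and concavity of $C$ give
$$r_1:=\frac1{2n}\sum_{i\in J}a_i\le\theta C(P_1/\theta),\qquad
r_2:=\frac1{2n}\sum_{i\notin J}b_i\le(1-\theta)C(P_2/(1-\theta)).$$
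Hence $(\min\{R_1,r_1\},\min\{R_2,r_2\})\in\mathcal T$. By (4) and Cauchy–Schwarz,
$$\Delta\le\frac1{2n}\sum_i\min\{a_i,b_i\}+o(1)\le\frac12\sqrt{\frac1n\sum_i a_ib_i}+o(1).$$
Therefore
$$\|M_1M_2\|_1\ge\operatorname{tr}(M_1M_2)\ge4\Delta^2n-o(n).\tag{5}$$

*Step 2: overlap lets the genie cancel power.* Apply Lemma 5 to the centered codewords. By (3), (5) and $2\sqrt{P_1P_2}\le P$, the resulting coupling satisfies
$$\sigma^2:=\frac1n\operatorname{tr}\operatorname{Cov}(X+Y)\le P-8\rho\Delta^2+\rho^2P+o(1).$$
The Gaussian maximum-entropy bound and concavity give
$$\frac1nI(U,V;Z^n)\le C(\sigma^2)\le C(P)+\frac{\sigma^2-P}{2(1+P)}.$$
Put $w=4\Delta^2/(1+P)$. Substituting in (1) and letting $n\to\infty$ yields
$$R_1+R_2\le C(P)-\rho w+\frac{\rho^2}2-\frac12\ln(1-\rho^2).$$

Taking $\rho=0$ shows that $\Delta\le R_1+R_2\le C(P)$. Hence $w\le\ln^2(1+P)/(1+P)\le1$. For $\rho\le1/2$ we have $-\frac12\ln(1-\rho^2)\le\frac23\rho^2$. Taking $\rho=3w/7$ now gives
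$$C(P)-R_1-R_2\ge\frac{3w^2}{14}\ge\frac{3\Delta^4}{(1+P)^2}.$$

*Step 3: the sum-capacity face.* A point of $\mathcal R_{\max}$ with sum rate $C(P)$ must have $\Delta=0$, so it lies in $\mathcal T$. By strict concavity,
$$\theta C(P_1/\theta)+(1-\theta)C(P_2/(1-\theta))\le C(P),$$
with equality exactly when $\theta=P_1/P$. This gives the stated point, and time division achieves it.

With more users, merge all users other than user $i$. Under independent uniform messages, the sum of their codewords has covariance trace at most $n(P-P_i)$. Thus (3) holds for the resulting two-user code. The two-user argument forces $R_i=(P_i/P)C(P)$ for every $i$, and time division again achieves this point. ∎

## 4. Discrete channels

Write $W_{xy}=W(\cdot|x,y)$. Call $W$ *regular* if all its entries are positive and its $|\mathcal X||\mathcal Y|$ rows are linearly independent. Under the hypotheses of Theorem 2, the regular channels form an open set of full measure.

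Fix $\mu\ge0$. For input laws $p,q$, define
$$Q_y=\sum_xp(x)W_{xy},\qquad Q=\sum_yq(y)Q_y,$$
$$\Gamma_{pq}(x,y)=D(W_{xy}\|Q)+\mu D(W_{xy}\|Q_y),$$
$$F(p,q)=p^{\mathsf T}\Gamma_{pq}\,q=I(X,Y;Z)+\mu I(X;Z|Y).$$
By the Ahlswede–Liao theorem, the maximum of $(1+\mu)R_1+R_2$ over $\mathcal R_{\rm avg}$ is $F^*=\max_{p,q}F(p,q)$.

**Proposition 7.** Let $W$ be regular. If some point of $\mathcal R_{\max}$ satisfies $(1+\mu)R_1+R_2=F^*$, then $F$ has a maximizer $(p,q)$ for which $\Gamma_{pq}$ is constant on $\operatorname{supp}p\times\operatorname{supp}q$.

*Proof.* Suppose there is no such maximizer. Take codes achieving the given point.

*Step 1: consequences of optimality.* Start with independent uniform messages. Let $p_t,q_t,Q^{(t)}$ be the laws of $X_t,Y_t,Z_t$, and put $\Gamma_t=\Gamma_{p_tq_t}$. We use the identity
$$I(U,V;Z^n)=\sum_t\mathbb E D(W_{X_tY_t}\|Q^{(t)})-D\Big(P_{Z^n}\Big\|\prod_tQ^{(t)}\Big)$$
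and the bound
$$I(U;Z^n|V)\le\sum_t\mathbb E D\Big(W_{X_tY_t}\Big\|\sum_xp_t(x)W_{xY_t}\Big).$$
Both hold for every joint message law.

For independent messages, adding (1) to $\mu$ times (2) gives
$$\sum_t\big(F^*-F(p_t,q_t)\big)+D\Big(P_{Z^n}\Big\|\prod_tQ^{(t)}\Big)=o(n).\tag{6}$$
Every term on the left is nonnegative.

Let $e_x,e_y$ denote standard basis vectors. Define
$$a=(e_{X_t}-p_t)_{t\le n},\qquad b=(e_{Y_t}-q_t)_{t\le n},\qquad\Gamma=\operatorname{diag}(\Gamma_1,\dots,\Gamma_n).$$
Positivity of $W$ gives $\|\Gamma\|=O(1)$. For any coupling with uniform marginals,
$$\sum_t\mathbb E\,\Gamma_t(X_t,Y_t)=\sum_tF(p_t,q_t)+\mathbb E\langle a,\Gamma b\rangle.$$
The same combination of (1) and (2) therefore gives, for every such coupling,
$$\mathbb E\langle a,\Gamma b\rangle\ge-(1+\mu)I(U;V)-o(n).\tag{7}$$
We will construct a coupling that violates (7).

*Step 2: the auxiliary receivers.* Put $K(p)=\operatorname{diag}(p)-pp^{\mathsf T}$. Let $K_1$ and $K_2$ be block diagonal, with blocks $K(p_t)$ and $K(q_t)$ respectively. Write $\approx$ when two matrices differ by $o(n)$ in the norm $\|\cdot\|_1$.

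Run a copy of the channel with independent messages. Marton's inequality [16] says that a law at divergence $D$ from a product law on $n$ coordinates can be coupled to it with expected Hamming distance at most $\sqrt{nD/2}$. By (6), we can thus couple $Z^n$ to $\xi\sim\prod_tQ^{(t)}$ with expected Hamming distance $o(n)$.

By linear independence of the rows, there is a function $f:\mathcal Z\to\mathbb R^{\mathcal X}$ with $\sum_zW(z|x,y)f(z)=e_x$ for all $x,y$. Put
$$\alpha=(f(Z_t)-p_t)_{t\le n},\qquad\tilde\alpha=(f(\xi_t)-p_t)_{t\le n}.$$
The vectors $a,\alpha,\tilde\alpha$ are centered and have squared norm $O(n)$. Also $\mathbb E|\alpha-\tilde\alpha|^2=o(n)$. The inequality $\|\mathbb E[\zeta\zeta'^{\mathsf T}]\|_1\le\mathbb E[|\zeta||\zeta'|]$ then gives
$$\mathbb E[a\tilde\alpha^{\mathsf T}]\approx\mathbb E[a\alpha^{\mathsf T}]=\mathbb E[aa^{\mathsf T}],\qquad
\mathbb E[\alpha\alpha^{\mathsf T}]\approx\mathbb E[\tilde\alpha\tilde\alpha^{\mathsf T}].$$
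The equality uses $\mathbb E[\alpha|U,V]=a$.

By memorylessness, $\mathbb E[aa^{\mathsf T}]$ and $\mathbb E[\alpha\alpha^{\mathsf T}]$ have the same off-diagonal blocks. Their block-diagonal parts are $K_1$ and $\mathbb E[\tilde\alpha\tilde\alpha^{\mathsf T}]$ respectively. Consequently
$$\mathbb E[aa^{\mathsf T}]-K_1=\mathbb E[\alpha\alpha^{\mathsf T}]-\mathbb E[\tilde\alpha\tilde\alpha^{\mathsf T}]\approx0,$$
and so $\mathbb E[a\tilde\alpha^{\mathsf T}]\approx K_1$.

Given all these variables, draw vectors $G_t\in\mathbb R^{\mathcal X}$ independently, with densities
$$\varphi(g)\big(1+\gamma\langle\operatorname{sgn}g,\tilde\alpha_t\rangle\big).$$
Here $\varphi$ is the standard Gaussian density and the sign is taken coordinatewise. The constant $\gamma>0$ depends only on $W$ and is small enough to make the densities nonnegative.

The $\tilde\alpha_t$ are independent and centered, so $G=(G_t)_t$ is standard Gaussian. Its conditional mean is $\gamma'\tilde\alpha$, where $\gamma'=\gamma\sqrt{2/\pi}$. Carry out the same construction for user 2, taking $\gamma$ small enough for both users. We obtain joint laws of $(U,G)$ and $(V,G')$ with
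$$A:=\mathbb E[aG^{\mathsf T}]\approx\gamma'K_1,\qquad B:=\mathbb E[bG'^{\mathsf T}]\approx\gamma'K_2.\tag{8}$$

*Step 3: the interaction has order $n$.* At a maximizer $(p,q)$, the first-order conditions are
$$\sum_yq(y)\Gamma_{pq}(x,y)=F^*\quad(x\in\operatorname{supp}p),\qquad
\sum_xp(x)\Gamma_{pq}(x,y)=F^*\quad(y\in\operatorname{supp}q).$$
The matrix $K(p)\Gamma_{pq}K(q)$ therefore has entries $p(x)q(y)(\Gamma_{pq}(x,y)-F^*)$. By our assumption it is nonzero.

By continuity and compactness, its operator norm is at least some $c_0>0$ whenever $F(p,q)$ is sufficiently close to $F^*$. By (6), this applies to $(p_t,q_t)$ for all but $o(n)$ indices $t$. Hence $K_1\Gamma K_2$ has at least $n-o(n)$ singular values that are at least $c_0$.

Choose $\eta_n\to0$ so that both errors in (8) have trace norm at most $\eta_n^2n$. By singular value decomposition, each error is the sum of a matrix of rank at most $\eta_nn$ and a matrix of operator norm at most $\eta_n$. Thus
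$$A^{\mathsf T}\Gamma B=\gamma'^2K_1\Gamma K_2+E'+E'',\qquad\operatorname{rank}E'=o(n),\quad\|E''\|=o(1).$$
Weyl's singular value inequalities give $\|A^{\mathsf T}\Gamma B\|_1\ge\gamma'^2c_0n-o(n)$.

Pad $G$ or $G'$ with independent Gaussian coordinates so that both have the same dimension $d=O(n)$. Apply Lemma 5 to $a$ and $\Gamma b$. For $\rho\le1/2$, it gives a coupling with
$$I(U;V)=O(\rho^2n),\qquad\mathbb E\langle a,\Gamma b\rangle\le-\gamma'^2c_0\rho n+O(\rho^2n)+o(n).$$
For a sufficiently small fixed $\rho>0$, this contradicts (7). ∎

It remains to show that the condition in Proposition 7 is exceptional when both users are active.

**Lemma 8.** Fix $\mu\ge0$ and alphabets as in Theorem 2. For almost every regular $W$, there are no $p,q$, each with at least two support points, such that $\Gamma_{pq}$ is constant on $\operatorname{supp}p\times\operatorname{supp}q$.

*Proof.* Fix the supports $\mathcal X_0,\mathcal Y_0$; there are finitely many choices. The pairs $(p,q)$ with these supports form a manifold of dimension $k=|\mathcal X_0|+|\mathcal Y_0|-2$.

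Let $\Phi(W,p,q)$ be the restriction of $\Gamma_{pq}$ to $\mathcal X_0\times\mathcal Y_0$, taken modulo constants. This is a smooth map into a space of dimension $|\mathcal X_0||\mathcal Y_0|-1>k$. The zeros at which $d\Phi$ is onto form a manifold whose dimension is smaller than that of the channel space. Their projection to the channel space is therefore null.

Now consider a point at which $d\Phi$ is not onto. Some nonzero combination $\sum_{x,y}\lambda_{xy}\Gamma_{pq}(x,y)$ has zero derivative there. Choose $(x,y)$ with $\lambda_{xy}\ne0$, and choose $x'\in\mathcal X_0\setminus\{x\}$.

For a vector $\delta$ with $\sum_z\delta(z)=0$, perturb $W_{xy}$ in direction $\delta/p(x)$ and $W_{x'y}$ in direction $-\delta/p(x')$. This fixes $Q$ and all the $Q_y$. The derivative of the combination is
$$\Big\langle\delta,\ \frac{\lambda_{xy}}{p(x)}\ell_x-\frac{\lambda_{x'y}}{p(x')}\ell_{x'}\Big\rangle,\qquad
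\ell_x:=(1+\mu)\ln W_{xy}-\ln Q-\mu\ln Q_y.$$
It vanishes for all such $\delta$. Hence $\ell_x-\tau\ell_{x'}$ is constant in $z$ for some real $\tau$. We have $\tau\ne1$, since $W_{xy}\ne W_{x'y}$. Therefore
$$\ln Q=\frac{1+\mu}{1-\tau}\big(\ln W_{xy}-\tau\ln W_{x'y}\big)-\mu\ln Q_y+\text{constant}.$$
Normalization fixes the constant. So $Q$ is a smooth function of $p$, $\tau$, and the rows with second input $y$.

Choose $y'\in\mathcal Y_0\setminus\{y\}$. Since $Q$ is the $p\times q$ mixture of the rows, $W_{xy'}$ is a smooth function of the other rows and the $k+1$ parameters $(p,q,\tau)$. A row has $|\mathcal Z|-1$ degrees of freedom, whereas
$$k+1\le|\mathcal X|+|\mathcal Y|-1<|\mathcal Z|-1.$$
These channels thus lie in finitely many smooth images of lower-dimensional manifolds, and also form a null set. ∎

**Proof of Theorem 2.** Discard the nonregular channels. Also discard the null sets of Lemma 8 for all rational $\mu\ge0$ and both orderings of the users.

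Fix such a $\mu$, and suppose that $(1+\mu)R_1+R_2$ has the same maximum over both regions. By Proposition 7 and Lemma 8, some maximizer of $F$ has $p$ or $q$ concentrated at one point. Hence
$$F^*\le\max\{(1+\mu)C_1,\,C_2\}.$$
The right side is the maximum over the time-sharing triangle. Conversely, if $F^*$ equals this value, the two maxima agree, because the triangle lies in $\mathcal R_{\max}$.

The case $\mu=0$ is assertion 2. For assertion 1, the directions $(1+\mu,1)$ and $(1,1+\mu)$ with rational $\mu$ are dense among nonnegative directions. The maxima in these directions determine a compact, convex, downward-closed subset of the nonnegative quadrant. ∎

## 5. The binary adder channel

Recode the inputs as $\pm1$. Let $X,Y$ be independent and uniform on $\mathcal A,\mathcal B$.

The sums $x+y$ are distinct. So are the differences, because $x-y=x'-y'$ implies $x+y'=x'+y$. The weight $e^{sx_ty_t}$ equals $e^s$ when $x_t-y_t=0$, and $e^{-s}$ when $x_t-y_t=\pm2$. Summing over all possible difference vectors, and then arguing in the same way with sums, gives
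$$|\mathcal A||\mathcal B|\;\mathbb E e^{\pm s\langle X,Y\rangle}\le(e^s+2e^{-s})^n.\tag{9}$$
This is van Tilborg's counting bound, in the form used in [12].

We need a lower bound on the expectation. Regard $Y$ as an auxiliary output for user 1. It selects a weighted list of codewords $x$, with weights $e^{s\langle x,Y\rangle}$. The next lemma bounds the total weight of this list. It replaces the list-size lemma of [11], whose auxiliary output comes from a memoryless channel.

For $m,m'\in[-1,1]$, define
$$\omega_s(m,m')=\max_\pi\{s\,\mathbb E_\pi[xy]-I_\pi(x;y)\},$$
where $\pi$ ranges over couplings of two signs with means $m$ and $m'$.

**Lemma 9.** Let $X,Y$ be independent random vectors in $\{\pm1\}^n$. Put $m_t=\mathbb E[X_t|X_{<t}]$ and $m'_t=\mathbb E[Y_t|Y_{>t}]$. For every real $s$,
$$\ln\mathbb E e^{s\langle X,Y\rangle}\ge\mathbb E_Y\ln\mathbb E_Xe^{s\langle X,Y\rangle}\ge\sum_{t=1}^n\mathbb E\,\omega_s(m_t,m'_t).$$

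The vectors are revealed in opposite orders, as in Csiszár's sum identity [1]. Rao and Yehudayoff [17] prove related anti-concentration bounds for point probabilities of $\langle X,Y\rangle$.

*Proof.* The first inequality is Jensen's. For the second, define
$$L_t(x_{<t},y_{\ge t})=\ln\mathbb E\Big[\exp\Big(s\sum_{j\ge t}X_jy_j\Big)\,\Big|\,X_{<t}=x_{<t}\Big],\qquad L_{n+1}=0.$$
Condition on $X_{<t}=x_{<t}$ and $Y_{>t}=y_{>t}$. Let $p,q$ be the conditional laws of $X_t,Y_t$. By independence, their means are $m_t,m'_t$.

Put $g(x)=L_{t+1}((x_{<t},x),y_{>t})$. This function does not depend on $y_t$. For any coupling $\pi$ of $p,q$ and any $y$ with $q(y)>0$, Jensen's inequality gives
$$L_t(x_{<t},(y,y_{>t}))=\ln\sum_xp(x)e^{sxy+g(x)}\ge\sum_x\pi(x|y)\Big(sxy+g(x)-\ln\frac{\pi(x|y)}{p(x)}\Big).$$
Average over $y\sim q$. The contribution of $g$ is $\sum_xp(x)g(x)$, whatever the coupling. Maximizing over $\pi$ and removing the conditioning yields
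$$\mathbb EL_t\ge\mathbb E\,\omega_s(m_t,m'_t)+\mathbb EL_{t+1}.$$
Sum over $t$. ∎

**Lemma 10.** Let $\kappa=(1-m^2)(1-m'^2)$ and $s_0=\frac14\ln7$. Then
$$\tfrac12\big(\omega_{s_0}(m,m')+\omega_{-s_0}(m,m')\big)\ge\psi(\kappa):=0.10333\,\kappa+0.00825\,\kappa^2+0.00165\,\kappa^3.$$

*Proof.* If $\kappa=0$, both sides vanish. Otherwise parametrize the couplings by their covariance $c$:
$$\pi(x,y)=\tfrac14\big((1+mx)(1+m'y)+cxy\big).$$
The mutual information is strictly convex in $c$. Its derivative is
$$\frac14\ln\frac{\pi(+,+)\pi(-,-)}{\pi(+,-)\pi(-,+)}=\frac14\ln\frac{\kappa+2c(1+mm')+c^2}{\kappa-2c(1-mm')+c^2},$$
which runs from $-\infty$ to $\infty$. The maximizer $c(s)$ is the point at which this derivative equals $s$. Moreover $\omega_0=0$ and $\frac d{ds}\omega_s=mm'+c(s)$.

For $s>0$, put $T=\tanh2s$. The equation for $c(s)$ becomes
$$Tc^2-2(1-Tmm')c+T\kappa=0.$$
Its roots are positive and have product $\kappa$. Since $|c|\le\sqrt\kappa$ by Cauchy–Schwarz, $c(s)$ is the smaller root. The same reasoning applies to $-c(-s)$. Thus
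$$c(s)=r(1-Tmm'),\qquad-c(-s)=r(1+Tmm'),\qquad r(b):=\frac{b-\sqrt{b^2-\kappa T^2}}T.$$
The function $r$ is convex on $b\ge T\sqrt\kappa$. Using the power series of $1-\sqrt{1-z}$, we get
$$\frac d{ds}\,\frac{\omega_s+\omega_{-s}}2=\frac{c(s)-c(-s)}2\ge r(1)\ge\frac{\kappa T}2+\frac{\kappa^2T^3}8+\frac{\kappa^3T^5}{16}.$$

Integrate from $0$ to $s_0$, using $ds=dT/(2(1-T^2))$ and $\tanh2s_0=3/4$. With $\ell=\ln(16/7)>0.826678$, the result is
$$\frac\ell8\,\kappa+\frac{\ell-9/16}{32}\,\kappa^2+\frac{\ell-9/16-81/512}{64}\,\kappa^3\ge\psi(\kappa).\qquad∎$$

Let $h$ be the binary entropy in bits. Let $\eta(v)=h\big((1-\sqrt{1-v})/2\big)$, which is the entropy of a sign with variance $v$.

**Lemma 11.** The function $\eta$ is increasing and concave on $[0,1]$, and $\eta(v)+\eta(v')\le1+\eta(vv')$.

*Proof.* The standard expansion
$$1-\eta(v)=\frac1{\ln2}\sum_{k\ge1}\frac{(1-v)^k}{2k(2k-1)}$$
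proves the first two claims. It also gives
$$v\eta'(v)=\frac1{2\ln2}\Big(1-\sum_{j\ge1}\frac{2(1-v)^j}{4j^2-1}\Big),$$
which is increasing in $v$. Hence $u\mapsto1-\eta(e^{-u})$ is concave on $[0,\infty)$. It vanishes at zero, so it is subadditive. This proves the inequality when $vv'>0$. The remaining case follows from $\eta(0)=0$ and $\eta\le1$. ∎

**Proof of Theorem 3.** Put
$$R=\frac1n\log_2(|\mathcal A||\mathcal B|),\qquad\bar\kappa=\frac1n\sum_t\mathbb E\big[(1-m_t^2)(1-m_t'^2)\big].$$
Apply the entropy chain rule forwards to $X$ and backwards to $Y$. Lemma 11 and Jensen's inequality give
$$R=\frac1n\sum_t\mathbb E\big[\eta(1-m_t^2)+\eta(1-m_t'^2)\big]\le1+\eta(\bar\kappa).\tag{10}$$
Next take logarithms in (9) at $s=s_0$, and average over the two signs. Lemmas 9 and 10, together with convexity of $\psi$, give
$$R\ln2\le\ln(2+\sqrt7)-\tfrac14\ln7-\psi(\bar\kappa)<1.049476-\psi(\bar\kappa).\tag{11}$$

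Suppose first that $\bar\kappa\le0.351$. Since $4(0.0972)(0.9028)>0.351$, inequality (10) gives
$$R\le1+h(0.0972)<1.4601.$$

Suppose instead that $\bar\kappa>0.351$. Then $\psi(\bar\kappa)>0.037356$, and (11) gives
$$R\ln2<1.012120<1.4602\ln2.$$
In both cases $R<1.4602$. ∎
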